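\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\tj}{\tilde\jmath}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Lifetime of vortex lines and breakdown of dynamic scaling\\
in a conserved Ginzburg--Landau model of phase ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three-dimensional Cahn--Hilliard dynamics of a complex order parameter (the conserved XY model) as the size $\eps$ of the vortex cores tends to zero. The theory of Bray and Rutenberg predicts that vortex lines of unit curvature evolve on the time scale $|\log\eps|^{-1}$, which amounts to the coarsening law $(t\log t)^{1/4}$. We prove that the lifetime of a vortex loop is instead $|\log\eps|^{-3}$, up to a power of $\log|\log\eps|$. We also prove that the scaling regime assumed in that theory, in which one length governs both the energy and the curvature of the lines, cannot persist. This holds for any algebraic growth law, with or without logarithmic corrections, and uniformly in the size of the system. The main tool is a lower bound for the slope of the energy, obtained from an integral form of Modica's gradient estimate.
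\end{abstract}

\noindent{\bf AMS (MOS) subject classification:} 35Q56, 35B25, 35K41, 49Q20, 82C26.

\section{Introduction}\label{sec:intro}

A system which is cooled abruptly into an ordered phase first develops a dense population of topological defects. It then coarsens, as the defects straighten, shrink and annihilate (see the review by Bray \cite{Bray}). The standard continuum models of this process are gradient flows of a Ginzburg--Landau energy. Two alternatives are basic in their classification:
\begin{itemize}
\item[-] the order parameter may be real, and then the defects are walls, or complex, and then they are vortices, which in three dimensions form lines;
\item[-] the order parameter may be nonconserved or conserved, which corresponds to the metric of $L^2$ or of $H^{-1}$ (Models A and B of \cite{HH}).
\end{itemize}

For three of the four combinations the motion of the defects has a rigorous theory. Walls move by mean curvature in the nonconserved case \cite{Ilm} and by the Mullins--Sekerka law in the conserved one \cite{ABC,Chen,Le}. Nonconserved vortices follow the gradient flow of a renormalized energy in the plane \cite{Lin,JS,SS} and move by curvature in space \cite{AS,BOS}. We know of no rigorous result on the motion of vortices in the fourth case, the conserved XY model. It reads
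\begin{equation}\label{flow}
\partial_t u=\Delta\mu,\qquad \mu=-\Delta u-\frac{1}{\eps^2}(1-|u|^2)u,
\end{equation}
where $u$ is complex valued, and it is the $H^{-1}$ gradient flow of
\begin{equation}\label{energy}
E_\eps(u)=\int\Big(\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2}\Big)dx .
\end{equation}

On the formal side there is a precise prediction, due to Bray and Rutenberg \cite{BR,RB}. Take $\eps=1$ in three dimensions, and assume {\em dynamic scaling}: a single length $\ell(t)$ describes both the spacing and the radius of curvature of the vortex lines. Then the energy per unit volume is of order $\ell^{-2}\log\ell$ and is dissipated at a rate of order $\dot\ell^2$, whence
\begin{equation}\label{BRlaw}
\ell(t)\sim (t\log t)^{1/4}.
\end{equation}
The same law was found from the linearized relaxation of a line \cite{Bray98}, and it fits the simulations of \cite{SR,PBR}. The validity of scaling is singled out in \cite{RB} as the major assumption of the theory, and to our knowledge it has been neither proved nor disproved for this model. If we take $\ell$ as the unit of length and set $\La=|\log\eps|$, then \eqref{BRlaw} says that lines of unit curvature move on the time scale $\La^{-1}$.

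Our purpose is to show that this prediction is false, and to identify the correct scale, which is $\La^{-3}$. Here is the reason, stated informally. The argument above lets the phase of $u$ follow the line. But a line can also retract and leave the phase almost unchanged, except for a thin wall across which it varies by $2\pi$. A wall of thickness $1/\La$ has energy of order $\La$, which the line tension can supply, and it changes $u$ by only $1/\La$ in $H^{-1}$. The squared distance divided by the released energy is $\La^{-3}$. The difficulty is to prove that every solution is forced to move this fast.

We write $\La_1=\log\La$ and call $Z(u)=\{|u|\le 1/2\}$ the vortex set. The argument is organized as follows.
\begin{itemize}
\item[Step 1] We consider a map $u$ on a ball with $E_\eps(u)\lesssim\La$ and $\|\mu\|_{H^1}\lesssim\La^2\La_1^{-8}$. We separate the vortices from the phase, and show that the tension of the lines, which is of order $\La$, is balanced by the force exerted on them by the phase gradient.
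\item[Step 2] We prove that this force is $o(\La)$ (Proposition~\ref{force}). Hence $Z(u)$ is close to a stationary network (Theorem~\ref{straight}). In other words, curved lines force a dissipation of order at least $\La^4\La_1^{-16}$, while \eqref{BRlaw} predicts $\La^2$.
\item[Step 3] We show that every solution in $\R^3$ with energy at most $M\La$ satisfies
$$\big|\{t>0:\ Z(u(t))\neq\emptyset\}\big|\le M\La^{-3}\La_1^{16},$$
and that a smooth vortex loop survives up to time $c\La^{-3}$ (Theorem~\ref{life}).
\item[Step 4] We return to $\eps=1$, on a torus of arbitrary size. We prove that in a scaling regime
$$t\le C\ell^4\,\frac{(\log\log\ell)^{16}}{(\log\ell)^{3}},$$
which excludes \eqref{BRlaw}. For disordered initial data we then exclude a lasting scaling regime for any length $\ell(t)$ growing at least like a power of $t$ (Theorem~\ref{noscaling}).
\end{itemize}

Several of our tools are known. As in the scheme of Sandier and Serfaty \cite{SS}, we combine the energy identity with lower bounds for the slope and for the distance travelled. The lower density bound and the use of the Hodge decomposition in Step 1 are adapted from \cite{LR,BBO}. The interplay between density bounds and traces of a Sobolev potential goes back to \cite{Sch,Ton} in the scalar case, and the end of Step 4 is the argument of Kohn and Otto \cite{KO}. The main new point is Step 2. There we prove an $H^1$ estimate for the function used by Modica \cite{Mod} in his gradient bound, in a form which tolerates both a nonconstant chemical potential and the presence of vortices.

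Let us also say what we do not prove. The powers of $\La_1$ are surely not optimal, and we do not derive a motion law on the scale $\La^{-3}$. Moreover, Theorem~\ref{noscaling} concerns the scaling of the vortex lines together with the energy. It leaves open whether the two-point correlation function alone has a scaling form.

\medskip
\noindent{\bf Plan of the paper.}
Section~\ref{setting} contains the notation and the basic properties of the flow. Step 1 is carried out in Section~\ref{prelim}, and the force is estimated in Section~\ref{sec:force}. The main results are stated and proved in Section~\ref{limit}.

\section{Setting and notation}\label{setting}

\paragraph{Conventions.}
For complex numbers we write $(z_1,z_2)={\rm Re}(\bar z_1z_2)$. We set $B_r=B_r(0)\subset\R^3$ and
$$\La=|\log\eps|,\qquad \La_1=\log\La,\qquad N=\La^2\La_1^{-8},\qquad s=\La^{-10}.$$
Our hypotheses contain a constant $M\ge1$, and $\eps$ is taken small in dependence on $M$. The constants $C,c>0$ may depend on $M$, unless they are called absolute. A quantity is {\em negligible} if it is bounded by $\eps^\gamma$, for some $\gamma>0$ independent of $\eps$ and $u$. It remains negligible when multiplied by a power of $\La$. We identify densities with the corresponding measures.

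By $K_r$ we denote a standard mollifier supported in $B_r$, and $G(x)=1/(4\pi|x|)$. For compactly supported vector fields,
\begin{equation}\label{hodge}
F=\curl(G*\curl F)-\nabla(G*\dv F).
\end{equation}

\paragraph{Currents and stresses.}
Given a smooth map $u$, let $\mu=\mu(u)$ be as in \eqref{flow}, and set
\begin{gather*}
y=1-|u|^2,\qquad w=\frac{y^2}{4\eps^2},\qquad e(u)=\frac12|\nabla u|^2+w,\qquad E(u;A)=\int_A e(u),\\
j=j(u)=(iu,\nabla u),\qquad \tau=(iu,\mu),\qquad \lambda=(u,\mu),\\
T(u)_{kl}=e(u)\delta_{kl}-(\partial_ku,\partial_lu).
\end{gather*}
Direct computations give
\begin{gather}
\dv j=-\tau,\qquad \dv T(u)=(\mu,\nabla u),\label{div}\\
-\Delta y+2\eps^{-2}|u|^2y=2|\nabla u|^2-2\lambda.\label{eqy}
\end{gather}
Let $f_u(x,r)=E(u;B_r(x))/r$. For $0<r\le R$ consider the field
$$X_{r,R}(z)=\frac{z-x}{\max\{|z-x|,r\}}-\frac{z-x}{\max\{|z-x|,R\}}.$$
It vanishes outside $B_R(x)$, and $|X_{r,R}|\le1$, $|\nabla X_{r,R}|\le C/r$. We have $\tr T(u)=e(u)+2w$, and the trace of $T(u)$ on any plane is at least $2w$. This gives the usual monotonicity inequality
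\begin{equation}\label{mono}
f_u(x,r)+2\int_r^R\frac{w(B_\varrho(x))}{\varrho^2}\,d\varrho\le f_u(x,R)+\int T(u):\nabla X_{r,R}.
\end{equation}

\paragraph{The flow.}
We write $\|g\|_{\dot H^{-1}}=\|(-\Delta)^{-1/2}g\|_2$.

\begin{prop}\label{exist}
Let $\Om$ be $\R^3$ or a flat three-dimensional torus, and let $u_0-1\in H^1(\Om)$. Then \eqref{flow} has a unique solution with $u-1\in C([0,\infty);H^1(\Om))$ and $u(0)=u_0$. For $t>0$ we have $u(t)-1\in H^k(\Om)$ for all $k$. For $0\le t_1\le t_2$,
\begin{gather}
E_\eps(u(t_2))+\int_{t_1}^{t_2}\|\nabla\mu\|_2^2\,dt=E_\eps(u(t_1)),\label{ed}\\
\|u(t_2)-u(t_1)\|_{\dot H^{-1}}^2\le (t_2-t_1)\,E_\eps(u(t_1)).\label{dist}
\end{gather}
\end{prop}

\begin{proof}
The map $u-1\mapsto yu$ is locally Lipschitz from $H^1$ to $L^2$, and $\Delta e^{-t\Delta^2}$ maps $L^2$ to $H^1$ with norm at most $Ct^{-3/4}$ for $t\le1$. So the contraction principle gives a unique local solution, which is smooth for $t>0$ by bootstrap. Testing with $\mu$ gives \eqref{ed}, and \eqref{dist} follows because $\|\partial_tu\|_{\dot H^{-1}}=\|\nabla\mu\|_2$. These two relations bound $u-u_0$ in $\dot H^1\cap\dot H^{-1}$, hence in $H^1$, on bounded time intervals. Thus the solution is global.
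\end{proof}

\section{The vortex set: preliminary results}\label{prelim}

\subsection{Hypotheses}
In this section and in the next one, time plays no role. We consider a smooth map $u:\overline{B_8}\to\mathbb C$ such that
\begin{itemize}
\item[(HP1)] $E(u;B_8)\le M\La$;
\item[(HP2)] $\|\mu\|_{H^1(B_8)}\le MN$.
\end{itemize}
In particular $\|\mu\|_{L^6(B_8)}\le\La^2$. We write $Z=Z(u)$.

\subsection{Estimates at small scales}

\begin{lemma}\label{bounds}
In $B_7$ we have $|u|\le2$ and $|\nabla u|\le C/\eps$, with $C$ absolute. For every fixed $p<\infty$ the norm $\|y\|_{L^p(B_7)}$ is negligible. If $0<r\le R\le1$ and $B_R(x)\subset B_7$, then
\begin{equation}\label{monou}
f_u(x,r)+2\int_r^R\frac{w(B_\varrho(x))}{\varrho^2}\,d\varrho\le f_u(x,R)+R\La^3.
\end{equation}
\end{lemma}

\begin{proof}
By Kato's inequality, $g=(|u|-1)_+$ satisfies $-\Delta g+\eps^{-2}g\le|\mu|$. The fundamental solution $e^{-|x|/\eps}G(x)$ of this operator has $L^{6/5}$ norm $C\eps^{3/2}$ and decays exponentially. Testing with it, after a cutoff, we find $g\le C\eps^{3/2}\La^2$ in $B_{15/2}$. For $x\in B_7$, the Laplacian of $u(x+\eps\,\cdot)$ is then bounded in $L^6(B_1)$ by an absolute constant, and the gradient bound follows. The claim on $y$ follows from $\|y\|_2\le C\eps\La^{1/2}$ and $|y|\le3$. Finally, by \eqref{div} the last term in \eqref{mono} is at most $\|\mu\|_6|B_R|^{1/3}\|\nabla u\|_2\le R\La^3$.
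\end{proof}

We fix a smooth function $\beta$ on $[0,\infty)$ with $\beta(t)=1/t$ for $t\ge1/4$, and set $\tj=\beta(|u|^2)\,j$. Outside $Z$ this is locally the gradient of the phase of $u$. By Lemma~\ref{bounds}, in $B_7$ we have, with $C$ absolute,
\begin{equation}\label{jtilde}
|\curl\tj|\le C\eps^{-2}{\bf 1}_Z\le Cw,\qquad |j-\tj|\le C|y||\nabla u|.
\end{equation}
In particular $\|j-\tj\|_{L^{3/2}(B_7)}$ is negligible.

The first part of the next lemma is a version with forcing of the $\eta$-ellipticity theorem of \cite{LR,BBO}.

\begin{lemma}\label{eta}
Let $x\in Z\cap B_6$. Then:
\begin{itemize}
\item[(i)] $f_u(x,s)\ge c_1\La$, with $c_1>0$ absolute;
\item[(ii)] there is $\varrho\in[\eps,\sqrt\eps]$ such that
$$E(u;B_\varrho(x))\ge c\varrho,\qquad w(B_\varrho(x))\le C\frac{\La_1}{\La}E(u;B_\varrho(x)).$$
\end{itemize}
\end{lemma}

\begin{proof}
All constants in this proof are absolute. Let $\theta\le1/8$, to be fixed below, and let $r_k=\theta^{-k}\eps$ for $0\le k\le n$, where $n$ is the largest index with $r_n\le\sqrt\eps$. Thus $n\ge c\La$. Set
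$$f_k=f_u(x,r_k),\qquad w_k=\frac{w(B_{r_k}(x))}{r_k},\qquad \hat f_k=f_k+k\sqrt\eps\,\La^3 .$$
The gradient bound gives $f_0\ge c_0>0$. By \eqref{monou},
\begin{equation}\label{steps}
\hat f_{k+1}\ge\hat f_k+w_k,\qquad c_0\le\hat f_k\le3\La^3,\qquad f_k\ge\tfrac34\hat f_k .
\end{equation}
Hence $\sum_{k<n}\log(1+w_k/\hat f_k)\le C\La_1$. As $w_k\le\hat f_k$, some $k$ satisfies $w_k\le C\La_1\La^{-1}f_k$. This is (ii).

For (i) we claim that $\theta$ and $\eta\in(0,1)$ can be chosen so that
\begin{equation}\label{decay}
w_{k+1}\le\eta\quad\Longrightarrow\quad f_k\le\tfrac12f_{k+1}.
\end{equation}
Rescale $B_{r_{k+1}}(x)$ to $B_1$, keeping the notation, and put $f=f_{k+1}$. Then $E(u;B_1)=f\ge c_0/2$ and $w(B_1)\le\eta$, and the rescaled $\mu$ is negligible in $L^6(B_1)$. From the gradient bound,
\begin{equation}\label{small}
\int_{B_1}y^2|\nabla u|^2\le C\eta,\qquad\int_{B_1}|y||\nabla u|^2\le C\sqrt{\eta f}.
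\end{equation}
Moreover \eqref{monou}, centered at $z\in B_{1/2}$ and with $r\to0$, gives
\begin{equation}\label{pot}
\int_{B_1}\frac{w(z')}{|z-z'|}\,dz'\le Cf .
\end{equation}
Let $\zeta$ be a cutoff supported in $B_{1/2}$ and equal to $1$ in $B_{1/4}$. We apply \eqref{hodge} to $\zeta j$, writing
\begin{gather*}
\curl(\zeta j)=\zeta\curl\tj+\curl\big(\zeta(j-\tj)\big)+\nabla\zeta\times\tj,\\
\dv(\zeta j)=-\zeta\tau+\nabla\zeta\cdot j.
\end{gather*}
By \eqref{jtilde} and \eqref{pot}, the contribution of $\zeta\curl\tj$ has squared $L^2$ norm at most
$$C\int_{B_{1/2}}\int_{B_{1/2}}\frac{w(z)w(z')}{|z-z'|}\,dz\,dz'\le C\eta f.$$
The contribution of $j-\tj$ has squared $L^2$ norm at most $C\eta$, by \eqref{small}. That of $\tau$ is negligible, and those of $\nabla\zeta$ are bounded by $C\sqrt f$ in $B_{1/8}$. Therefore
$$\int_{B_\theta}|j|^2\le C(\theta^3f+\eta f+\eta)+o(1).$$
Testing \eqref{eqy} with $\zeta^2y$ gives $\int\zeta^2|\nabla y|^2\le C(\eta+\sqrt{\eta f})+o(1)$. Since $|\nabla u|^2=|j|^2+\frac14|\nabla y|^2+y|\nabla u|^2$ and $f\ge c_0/2$, we conclude that
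$$\theta f_k=E(u;B_\theta)\le C\big(\theta^3+\sqrt\eta+o(1)\big)f .$$
Choosing first $\theta$ and then $\eta$, we obtain \eqref{decay}.

By \eqref{steps}, the conclusion of \eqref{decay} implies $\hat f_{k+1}\ge\frac32\hat f_k$, so it holds for at most $C\La_1$ indices. For all the others $w_{k+1}>\eta$. Then \eqref{steps} gives $f_n\ge c\La$, and (i) follows from \eqref{monou}.
\end{proof}

We measure the length of the vortex lines by
$$m=\eps^{-2}{\bf 1}_{Z\cap B_6}\,dx\le 8w .$$
Applying the Besicovitch covering theorem to the balls of Lemma~\ref{eta}(ii), we get
\begin{equation}\label{mass}
m(\R^3)\le C\La_1 .
\end{equation}

\subsection{Separating the phase from the vortices}

Let $a=\nabla\phi$ be the orthogonal projection of $j$ onto the gradients in $L^2(B_6)$, and define
$$v=e^{-i\phi}u,\qquad\tilde\mu=e^{-i\phi}\mu .$$
Then $\dv a=-\tau$ and $\|a\|_2\le2\|\nabla u\|_{L^2(B_6)}$. Together with interior elliptic estimates, this gives
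\begin{equation}\label{abounds}
E(v;B_6)\le25E(u;B_6),\qquad \|a\|_{W^{1,6}(B_5)}+\|a\|_{C^{0,1/2}(B_5)}\le C\La^2 .
\end{equation}
We also have
\begin{equation}\label{jv}
j(v)=\tj-a+b,\qquad b:=j-\tj+ya,
\end{equation}
and $\|b\|_{L^{3/2}(B_5)}$ is negligible.

Now $e(u)\le2e(v)+4|a|^2$, and the integral of $|a|^2$ over a ball of radius $r\le s$ in $B_5$ is $o(r)$. Therefore Lemma~\ref{eta} and the covering theorem yield
\begin{align}
&f_v(x,s)\ge \tfrac13c_1\La&&\text{if }x\in Z\cap B_4,\label{lowerv}\\
&m(B_r(x))\le C\frac{\La_1}{\La}E(v;B_{2r}(x))&&\text{if }r\ge s\text{ and }B_{2r}(x)\subset B_4.\label{coverv}
\end{align}

\begin{lemma}\label{biot}
There is a function $\RRR$, negligible in $L^{3/2}(B_4)$, such that
$$|\tj-a|(x)\le C\int\frac{dm(z)}{|x-z|^2}+C\La_1+\RRR(x)\qquad\text{for }x\in B_4 .$$
\end{lemma}

\begin{proof}
By the Poincar\'e lemma in the form of \cite{IL}, in $B_6$ we can write $\tj=\nabla\phi_0+b_0$, where
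$$|b_0(x)|\le C\int_{B_6}\frac{|\curl\tj(z)|}{|x-z|^{2}}\,dz.$$
By \eqref{jtilde} and \eqref{mass}, $\|b_0\|_{6/5}\le C\La_1$. The Helmholtz projection is bounded on $L^{6/5}(B_6)$ (see \cite[Chapter III]{Galdi}), and it maps $b_0+j-\tj$ to $j-a$. Hence $j-a$ and $\tj-a$ are $O(\La_1)$ in $L^1(B_6)$.

Let $\zeta$ be a cutoff supported in $B_6$ and equal to $1$ in $B_5$. Apply \eqref{hodge} to $F=\zeta(\tj-a)$, for which
\begin{gather*}
\curl F=\zeta\curl\tj+\nabla\zeta\times(\tj-a),\\
\dv F=\dv\big(\zeta(\tj-j)\big)+\nabla\zeta\cdot(j-a).
\end{gather*}
The term $\zeta\curl\tj$ gives the integral in the statement. The terms with $\nabla\zeta$ contribute $O(\La_1)$ in $B_4$. The remaining one is negligible in $L^{3/2}$ by the Calder\'on--Zygmund inequality.
\end{proof}

The next lemma is the balance of forces. Its left-hand side is the first variation of the energy of the lines, and its right-hand side bounds the force exerted on them by the phase.

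\begin{lemma}\label{stress}
If $X$ is a Lipschitz field which vanishes outside $B_4$, with $|X|\le1$ and $|\nabla X|\le C/s$, then
\begin{equation}\label{balance}
\Big|\int T(v):\nabla X\Big|\le C\int|X||a|\,dm+1 .
\end{equation}
In particular, if $s\le r\le R$ and $B_R(x)\subset B_4$, then
\begin{equation}\label{monov}
f_v(x,r)\le f_v(x,R)+C\int_{B_R(x)}|a|\,dm+1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $u=e^{i\phi}v$ and $\dv a=-\tau$,
$$\mu(v)=\tilde\mu-i\tau v+2i\,a\cdot\nabla v-|a|^2v .$$
From $|v|^2\tilde\mu=\lambda v+i\tau v$ we get $\tilde\mu-i\tau v=\lambda v+y\tilde\mu$. Moreover $(v,\nabla v)=-\frac12\nabla y$ and $2(i\,a\cdot\nabla v,\nabla v)=\curl j(v)\times a$. So \eqref{div}, applied to $v$, and \eqref{jv} give
$$\dv T(v)=\curl\tj\times a+\curl b\times a+\tfrac12(|a|^2-\lambda)\nabla y+y\,(\tilde\mu,\nabla v).$$
We multiply by $X$ and integrate. The first term is estimated by \eqref{jtilde}. After integrating by parts in the second and third, the other three are bounded by
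\begin{gather*}
\|b\|_{3/2}\|\curl(a\times X)\|_3,\qquad\|y\|_3\big\|\dv\big((|a|^2-\lambda)X\big)\big\|_{3/2},\\
\|y\|_3\|\mu\|_6\|\nabla v\|_2,
\end{gather*}
with norms taken in $B_4$. In each product the first factor is negligible and the rest is bounded by a power of $\La$. This proves \eqref{balance}, and \eqref{monov} follows from \eqref{mono}.
\end{proof}

\section{Estimate of the force on the vortex lines}\label{sec:force}

The equation $\dv a=-\tau$, by linear theory, would only bound $a$ in terms of $\mu$, which is almost of order $\La^2$. We are going to bound $|a|^2$ in terms of $\mu$. The following lemma is the source of this gain.

\begin{lemma}\label{Pfun}
Let $B'\subset B''\subset B_4$ be concentric balls whose radii differ by $\delta\le1$. On $\overline{B''}$, let $a$ be a smooth curl-free field, let $\psi$ be smooth, and let $h\ge|\psi|+1$ be Lipschitz. Set $g=\nabla\psi+a\dv a$. Then there is $q\in H^1_0(B'')$ such that $|a|^2\le2q+6h$ in $B'$ and
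$$\|q\|_{H^1}\le C\big(\|g\|_2+\delta^{-1}\|h\|_{H^1}+\delta^{-5/2}\|a\|_2^2\big),$$
where the norms are taken in $B''$ and $C$ is absolute.
\end{lemma}

\begin{proof}
Let $Q=\nabla\frac{|a|^2}{2}-a\dv a$. Where $a\ne0$, set $\nn=a/|a|$ and $\Pi=I-\nn\otimes\nn$. Since $\nabla a$ is symmetric,
$$\frac{Q}{|a|^2}=(\nn\cdot\nabla)\nn-\nn\dv\nn,\qquad \tr\big((\nabla\nn)^2\big)=\frac{|\Pi\,\nabla a\,\Pi|^2}{|a|^2}\ge\frac12(\dv\nn)^2 .$$
As $Q\cdot\nn=-|a|^2\dv\nn$, it follows that
\begin{equation}\label{geom}
\dv\frac{Q}{|a|^2}=\tr\big((\nabla\nn)^2\big)-(\dv\nn)^2\ge-\frac{|Q|^2}{2|a|^4}.
\end{equation}

Define $p=(\frac12|a|^2+\psi-h)_+$, so that $|a|^2\le2p+4h$ everywhere. On $\{p>0\}$ we have $|a|^2\ge2p+2$ and $\nabla p=Q+g-\nabla h$. Let $\omega=p/|a|^2\le1/2$ on this set, and $\omega=0$ elsewhere. Take a cutoff $0\le\chi\le1$ supported in $B''$, equal to $1$ in $B'$, with $|\nabla\chi|\le C/\delta$, and let $\zeta=\chi^3$. Testing \eqref{geom} with $\zeta^2p^2$ gives
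$$2\int\zeta^2\omega\,\nabla p\cdot Q+2\int\zeta\omega p\,\nabla\zeta\cdot Q\le\frac12\int\zeta^2\omega^2|Q|^2\le\frac14\int\zeta^2\omega|Q|^2 .$$
We insert the expression for $\nabla p$ and use Young's inequality, obtaining
$$\int\zeta^2\omega\big(|Q|^2+|\nabla p|^2\big)\le C\int\big(|g|^2+|\nabla h|^2+\delta^{-2}\chi^4p^2\big).$$
Now let $q_0=(p-h)_+$ and $q=\zeta q_0$. Then $|a|^2\le2q_0+6h$, and $\omega\ge1/6$ on $\{q_0>0\}$. Hence
$$\|\nabla q\|_2^2\le C\Big(\|g\|_2^2+\delta^{-2}\|h\|_{H^1}^2+\delta^{-2}\int\chi^4q_0^2\Big).$$
Finally $\int\chi^4q_0^2\le\|q\|_6^{6/5}\|q_0\|_1^{4/5}$ and $q_0\le\frac12|a|^2$. The Sobolev and Young inequalities conclude the proof.
\end{proof}

Functions in $H^1(\R^3)$ have no trace on curves, but the failure is only logarithmic. We write $A_rh(z)=(\fint_{B_r(z)}|h|^2)^{1/2}$.

\begin{lemma}\label{trace}
Let $\sigma$ be a nonnegative measure on $B_4$ such that $\sigma(B_r(x))\le\Theta r$ for all $x\in\R^3$ and $r\ge s$. Set $I_\sigma(x)=\int(s+|x-z|)^{-2}d\sigma(z)$. Then for all $h\in H^1(\R^3)$,
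$$\int(A_sh)^2\,d\sigma\le C\Theta\La_1^2\|h\|_{H^1}^2,\qquad\|hI_\sigma\|_{L^2(B_4)}\le C\Theta\La_1^2\|h\|_{H^1}.$$
\end{lemma}

\begin{proof}
Let $\varrho_k=2^ks$ for $0\le k\le n$, where $\varrho_n\in[16,32)$. Then $n\le C\La_1$. By the Poincar\'e inequality,
$$A_\varrho h(z)\le A_{2\varrho}h(z)+C\Big(\frac1\varrho\int_{B_{2\varrho}(z)}|\nabla h|^2\Big)^{1/2}.$$
For $\varrho\ge s$, Fubini's theorem bounds the $L^2(\sigma)$ norm of the last term by $C\Theta^{1/2}\|\nabla h\|_2$. Since $A_{\varrho_n}h\le\|h\|_2$ and $\sigma(B_4)\le4\Theta$, summation gives
$$\|A_{\varrho_k}h\|_{L^2(\sigma)}\le C\Theta^{1/2}\La_1\|h\|_{H^1}\qquad\text{for all }k.$$
The case $k=0$ is the first assertion. For the second, note that $I_\sigma(x)\le C\sum_k\varrho_k^{-2}\sigma(B_{\varrho_k}(x))$ in $B_4$, and that
$$\int|h(x)|^2\,\frac{\sigma(B_{\varrho_k}(x))^2}{\varrho_k^4}\,dx\le C\Theta\int(A_{\varrho_k}h)^2\,d\sigma\le C\Theta^2\La_1^2\|h\|_{H^1}^2 .$$
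It remains to take square roots and sum over $k$.
\end{proof}

We can now estimate the total force $\FF(R)=\int_{B_R}|a|\,dm$.

\begin{prop}\label{force}
Under {\rm(HP1)} and {\rm(HP2)}, we have $\FF(2)\le C\La\La_1^{-1/4}$.
\end{prop}

\begin{proof}
\textbf{Choice of the radius.} The function $\Psi(R)=\La+\FF(R)$ is nondecreasing. By \eqref{mass} and \eqref{abounds}, $\La\le\Psi\le\La^3$ on $[2,3]$. Let $\delta=1/(16\La_1)$. Since $2^{4\La_1-1}>\La^2$, there is $R$ such that
$$2\le R<R+4\delta\le3,\qquad\Psi(R+4\delta)\le2\Psi(R).$$
Let $\sigma$ be the restriction of $m$ to $B_{R+3\delta}$, and set
$$\Theta=\La_1^2\,\Psi(R)/\La\ge\La_1^2 .$$

\textbf{Density of the lines.} We claim that $\sigma(B_r(x))\le C\Theta r$ for all $x$ and all $r\ge s$. If $r\ge\delta/8$, this follows from \eqref{mass}. If $r<\delta/8$ and the ball meets $B_{R+3\delta}$, then $B_{\delta/2}(x)\subset B_{R+4\delta}$. In this case \eqref{coverv} and \eqref{monov} give
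$$\sigma(B_r(x))\le C\frac{\La_1}{\La}\,r\Big(\frac{\La}{\delta}+\Psi(R+4\delta)\Big)\le C\Theta r .$$
So Lemma~\ref{trace} applies to $\sigma$. We shall use it for $\mu$, cut off outside $B_4$, whose $H^1$ norm is at most $CN$.

\textbf{The phase gradient.} Let $B''=B_{R+2\delta}$, $v_s=K_s*v$ and $\psi=(v_s,\tilde\mu)$. Then $|\psi|\le2|\mu|$ and
$$\nabla\psi=(iv_s,\tilde\mu)\,a+(v_s,e^{-i\phi}\nabla\mu)+(\nabla v_s,\tilde\mu).$$
Since $(iv,\tilde\mu)=\tau=-\dv a$, the field $g=\nabla\psi+a\dv a$ satisfies
\begin{equation}\label{g}
|g|\le|\mu||a||v_s-v|+2|\nabla\mu|+|\mu||\nabla v_s| .
\end{equation}
We have $\|v_s-v\|_{L^3(B'')}\le C(s\La^{1/2})^{2/3}\le\La^{-6}$. Hence the first two terms in \eqref{g} are $O(N)$ in $L^2(B'')$. For the third we use the identity
$$\nabla v=iv\,j(v)-\tfrac12\nabla(yv)+\tfrac32\,y\nabla v .$$
We convolve it with $K_s$ and apply \eqref{jv} and Lemma~\ref{biot}. The part of $m$ outside $B_{R+3\delta}$ contributes at most $C\La_1\delta^{-2}$ in $B''$. Convolution with $K_s$, with or without a derivative, costs only a power of $\La$. Therefore
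$$|\nabla v_s|\le CI_\sigma+C\La_1^3+\RRR'\qquad\text{in }B'',$$
with $\RRR'$ negligible in $L^3$. By Lemma~\ref{trace}, $\|g\|_{L^2(B'')}\le C\Theta\La_1^2N$.

We now apply Lemma~\ref{Pfun} with $B'=B_{R+\delta}$ and $h=2|\mu|+1$, recalling that $\|a\|_2^2\le C\La\le CN$. It provides $q\in H^1(\R^3)$ such that
\begin{equation}\label{q}
|a|^2\le2q+12|\mu|+6\quad\text{in }B_{R+\delta},\qquad\|q\|_{H^1}\le C\Theta\La_1^2N .
\end{equation}

\textbf{Conclusion.} By \eqref{abounds}, the oscillation of $a$ on a ball of radius $s$ in $B_5$ is at most $1$. So \eqref{q} implies $|a|^4\le C\big((A_sq)^2+(A_s\mu)^2+1\big)$ in $B_R$, and Lemma~\ref{trace} gives
$$\int_{B_R}|a|^4\,dm\le C\Theta^3\La_1^6N^2 .$$
By H\"older's inequality, \eqref{mass} and the definitions of $\Theta$ and $N$,
$$\FF(R)\le C\La_1^{9/4}\Theta^{3/4}N^{1/2}=C\La_1^{-1/4}\La\Big(\frac{\Psi(R)}{\La}\Big)^{3/4}\le C\La_1^{-1/4}\big(\La+\FF(R)\big).$$
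For small $\eps$ the last term can be absorbed, and $\FF(2)\le\FF(R)$.
\end{proof}

\section{The singular limit}\label{limit}

\subsection{Straightening of the vortex lines}

We shall use the following case of the rectifiability theorem of Ambrosio and Soner \cite[Theorem 3.8]{AS}. Let $\nu$ be a Radon measure on an open subset of $\R^3$, and let $S$ be a Borel field of symmetric matrices with $-I\le S\le I$ and $\tr S\ge1$. Suppose that $\dv(S\nu)=0$ and that $\limsup_{r\to0}\nu(B_r(x))/r>0$ for $\nu$-a.e.\ $x$. Then $\nu$ is the weight of a stationary rectifiable $1$-varifold.

\begin{theorem}\label{straight}
\begin{itemize}
\item[(i)] There is an absolute constant $\eta_0\in(0,1)$ with the following property. If $u$ satisfies {\rm(HP2)} and $E(u;B_8)\le\eta_0\La$, and $\eps$ is small depending on $M$, then $Z(u)\cap B_1=\emptyset$.
\item[(ii)] Let $\eps\to0$ along a sequence, and let $u_\eps$ satisfy {\rm(HP1)} and {\rm(HP2)} with the same $M$. Then, up to a subsequence, $Z(u_\eps)\cap\overline{B_2}$ converges in the Hausdorff sense to a compact set $Z_*$, possibly empty. The set $Z_*\cap B_2$ is the support of a stationary rectifiable $1$-varifold in $B_2$.
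\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{lowerv}, \eqref{monov} and Proposition~\ref{force},
\begin{equation}\label{density}
E(v;B_r(x))\ge\tfrac14c_1\La r\qquad\text{if }x\in Z\cap B_2\text{ and }s\le r\le2-|x| .
\end{equation}
Taking $r=1$ and recalling \eqref{abounds}, we obtain (i).

For (ii), pass to a subsequence along which the vortex sets converge and, as measures in $B_2$,
$$\La^{-1}e(v)\rightharpoonup\nu,\qquad\La^{-1}T(v)\rightharpoonup S\nu .$$
The form of $T(v)$ gives $-I\le S\le I$ and $\tr S\ge1$. By \eqref{balance} and Proposition~\ref{force}, $\dv(S\nu)=0$. By \eqref{density}, $\nu$ has positive lower density at every point of $Z_*\cap B_2$. In view of the theorem recalled above, it remains to show that $\nu(B_2\setminus Z_*)=0$.

Let $B_{4r}(x)$ have closure in $B_2\setminus Z_*$; the constants may now depend on $r$. For small $\eps$ we can write $u=\rho e^{i\vartheta}$ in this ball, with $1/2\le\rho\le2$ and $\tj=\nabla\vartheta$. Then
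$$\dv(\rho^2\nabla\vartheta)=-\tau,\qquad-\Delta\rho+\rho|\nabla\vartheta|^2-\eps^{-2}y\rho=\lambda/\rho .$$
By the first equation and Meyers' estimate \cite{Mey}, $\|\nabla\vartheta\|_{L^p(B_{3r}(x))}\le C\La^2$ for some absolute $p>2$. We test the second equation with $\zeta^2(\rho-1)$, where $\zeta$ is a cutoff between $B_{2r}(x)$ and $B_{3r}(x)$. This gives
$$\int_{B_{2r}(x)}\big(|\nabla\rho|^2+w\big)\le C\int_{B_{3r}(x)}|y|\big(|\nabla\vartheta|^2+|\mu|+|\nabla\rho|\big),$$
and the right-hand side is negligible.

Next, by Lemma~\ref{biot} and \eqref{mass}, the function $(|\nabla\vartheta-a|-C\La_1)_+$ is negligible in $L^{3/2}(B_{2r}(x))$. It is bounded by $C\La^2$ in $L^p$, so it is also negligible in $L^2$. Since $v=\rho e^{i(\vartheta-\phi)}$, we conclude that $E(v;B_{2r}(x))\le C\La_1^2=o(\La)$.
\end{proof}

The flow controls $\nabla\mu$, but (HP2) also involves the mean value of $\mu$. The latter can be estimated as soon as $u$ is not nearly constant. The use of an inner variation for this purpose comes from the scalar case \cite{Chen}.

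\begin{lemma}\label{mean}
Assume {\rm(HP1)} and $|\fint_{B_1}u|\le1-1/M$. Then
$$\|\mu\|_{H^1(B_8)}\le C\big(\La^{5/3}+\|\nabla\mu\|_{L^2(B_8)}\big).$$
\end{lemma}

\begin{proof}
Let $d=\|\nabla\mu\|_{L^2(B_8)}$, and write $\fint_{B_8}\mu=\alpha z_0$ with $\alpha\ge0$ and $|z_0|=1$. By the Poincar\'e inequality it suffices to bound $\alpha$. Set $\xi=(u,z_0)$ and $\xi'=(iu,z_0)$, and let $\xi_r$, $\xi'_r$ be their convolutions with $K_r$, where $r=\La^{-2/3}$. We have $|u|\le1+|y|^{1/2}$, and $\|y\|_2$ is negligible. Hence, in $B_2$, the functions $\xi_r$ and $\xi'_r$ are bounded by $2$ and their gradients by $C/r$. They differ from $\xi$ and $\xi'$ by at most $Cr\La^{1/2}=o(1)$ in $L^2$.

Let $\zeta\ge0$ be a cutoff supported in $B_2$ and equal to $1$ in $B_1$. Testing $\dv j=-\tau$ with $\zeta\xi_r'$ gives
\begin{equation}\label{mean1}
\alpha\Big|\int\zeta\,\xi'\xi'_r\Big|\le C(\La^{5/3}+d).
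\end{equation}
Next choose $\kappa\in\R$ such that $\zeta(\xi_r-\kappa)$ has zero integral. Bogovskii's operator maps $W^{k,4}_0$ to $W_0^{k+1,4}$ for $k=0,1$ (see \cite[Chapter III]{Galdi}). It provides a field $X$ supported in $B_2$ with $\dv X=\zeta(\xi_r-\kappa)$, $|X|\le C$ and $|\nabla X|\le C/r$. By \eqref{div},
$$\int T(u):\nabla X=\int(u,X\cdot\nabla\mu)+\int(u,\mu)\dv X .$$
Consequently
\begin{equation}\label{mean2}
\alpha\Big|\int\zeta(\xi-\kappa)(\xi_r-\kappa)\Big|\le C(\La^{5/3}+d).
\end{equation}
The sum of the integrals in \eqref{mean1} and \eqref{mean2} equals
$$\int\zeta|u-\kappa z_0|^2+o(1)\ge\int_{B_1}|u|^2-|B_1|\,\Big|\fint_{B_1}u\Big|^2+o(1)\ge c,$$
and the lemma follows.
\end{proof}

We now make precise what it means that the lines are curved at a scale $\ell$. We say that the ball $B_{2\ell}(x)$ is {\em $M$-bent} for $u$ if the following two conditions hold:
\begin{itemize}
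\item[-] some point of $Z(u)\cap B_\ell(x)$ has distance at least $\ell/M$ from the convex hull of $Z(u)\cap(B_{2\ell}(x)\setminus B_\ell(x))$, the distance from the empty set being infinite;
\item[-] $|\fint_{B_\ell(x)}u|\le1-1/M$.
\end{itemize}
Typical examples are a vortex loop of size comparable to $\ell$, and a vortex line crossing the ball with radius of curvature comparable to $\ell$. The second condition only asks that $u$ is not almost constant in $B_\ell(x)$.

\begin{prop}\label{slope}
For every $M\ge1$ there is $\eps_0>0$ such that the following holds. If $\eps\le\eps_0$, $u$ satisfies {\rm(HP1)}, and $B_2$ is $M$-bent for $u$, then
$$\int_{B_8}|\nabla\mu|^2\ge\La^4\La_1^{-16}.$$
\end{prop}

\begin{proof}
Suppose that this fails along a sequence $\eps\to0$. By Lemma~\ref{mean}, (HP2) holds with a larger constant. Let $Z_*$ and $\nu$ be as in Theorem~\ref{straight}(ii) and its proof. Passing to the limit in the definition of a bent ball, we find a point $z\in Z_*\cap\overline{B_1}$ and a compact convex set, possibly empty, which contains $Z_*\cap(B_2\setminus\overline{B_1})$ but not $z$. Choose a ball $B_\varrho(x_0)$ which contains this set and whose closure does not contain $z$.

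Let $H$ be smooth and nondecreasing, zero on $[0,\varrho]$ and positive on $(\varrho,\infty)$. Let $\chi\ge0$ be a cutoff supported in $B_2$ and equal to $1$ in $B_{3/2}$, and consider the field $\chi(x)H(|x-x_0|)(x-x_0)$. On the support of $\nu$, the factor $H$ vanishes wherever $\nabla\chi\ne0$. So the divergence of this field along any line is at least $\chi H$ there. Stationarity gives $\int\chi H\,d\nu=0$, which is impossible because $z$ belongs to the support of $\nu$.
\end{proof}

\subsection{The lifetime of a vortex loop}

We can now state the first main result. No preparation of the data is needed in part (i).

\begin{theorem}\label{life}
Let $u_\eps$ solve \eqref{flow} in $\R^3$, with $u_\eps(0)-1\in H^1(\R^3)$ and $E_\eps(u_\eps(0))\le M\La$.
\begin{itemize}
\item[(i)] For $\eps$ small depending only on $M$,
$$\big|\{t>0:\ Z(u_\eps(t))\ne\emptyset\}\big|\le M\La^{-3}\La_1^{16}.$$
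\item[(ii)] Let $\Gamma$ be a smooth embedded closed curve, and let $u_*:\R^3\setminus\Gamma\to\mathbb S^1$ be smooth, with nonzero winding number around $\Gamma$. Assume that $u_\eps(0)\rightharpoonup u_*$ in $H^1_{\rm loc}(\R^3\setminus\Gamma)$. Then for every ball $B$ centered on $\Gamma$ there is $c>0$ such that, for small $\eps$,
$$Z(u_\eps(t))\cap B\neq\emptyset\qquad\text{for }0<t\le c\La^{-3}.$$
\end{itemize}
In particular, for data as in {\rm(ii)}, the time $T_\eps=\inf\{t>0:Z(u_\eps(t))=\emptyset\}$ satisfies
$$c\La^{-3}\le T_\eps\le M\La^{-3}\La_1^{16}.$$
\end{theorem}

Such data exist for every $\Gamma$. It suffices to take a map $u_*$ equal to $1$ outside a ball, with $|\nabla u_*|\le C/{\rm dist}(\cdot,\Gamma)$, and to multiply it by $\min\{1,{\rm dist}(\cdot,\Gamma)/\eps\}$.

\begin{proof}
(i) Let $t>0$ be such that $\|\nabla\mu(t)\|_2\le N$. By the Sobolev inequality, $\|\mu(t)\|_6\le CN$. Given $x\in\R^3$, consider $u_\eps(x+R\,\cdot,t)$, where $R=M/\eta_0$. With $\eps/R$ in place of $\eps$, this map has energy at most $\eta_0\La\le\eta_0|\log(\eps/R)|$. It also satisfies (HP2), with a constant depending only on $M$. By Theorem~\ref{straight}(i), $x\notin Z(u_\eps(t))$.

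Thus $\|\nabla\mu(t)\|_2>N$ whenever the vortex set is not empty. By \eqref{ed}, the set of such times has measure at most $M\La/N^2$.

(ii) Write $u=u_\eps(t)$, $u_0=u_\eps(0)$, and let the constants depend on the data and on $B$. By mollifying a small circle around $\Gamma$, we find a divergence-free field $Y\in C_c^\infty(B\setminus\Gamma)$ with $\int Y\cdot j(u_*)=1$. Then $\int Y\cdot j(u_0)\to1$.

Suppose that $Z(u)\cap B=\emptyset$. Then $j(u)=(1-y)\nabla\vartheta$ in $B$ for a single-valued phase $\vartheta$, so that $|\int Y\cdot j(u)|\le C\eps\La$. Let $\zeta\in C_c^\infty(B\setminus\Gamma)$ be nonnegative and equal to $1$ on the support of $Y$. From the identity
$$j(u)-j(u_0)=\big(i(u-u_0),\nabla(u+u_0)\big)+\nabla(iu_0,u)$$
we deduce that
$$c\le\big(1+E_\eps(u)\big)\int\zeta|u-u_0|^2 .$$
On the other hand,
$$|u-u_0|^2=-2(u_0,u-u_0)+|u|^2-|u_0|^2,$$
and $\zeta u_0$ is bounded in $H^1$. So \eqref{dist} gives
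$$\int\zeta|u-u_0|^2\le C\big(\sqrt{t\La}+\eps\La^{1/2}\big).$$
Since $E_\eps(u)\le M\La$, the last term can be absorbed when we combine the two estimates, and we arrive at
\begin{equation}\label{wall}
\big(1+E_\eps(u)\big)^2\,t\La\ge c .
\end{equation}
In particular $t\ge c\La^{-3}$.
\end{proof}

\begin{remark}
Inequality \eqref{wall} also shows that $E_\eps(u_\eps(T_\eps))\ge c\La\La_1^{-8}$, and the proof shows that $u_\eps(T_\eps)\to u_*$ in $L^2_{\rm loc}(\R^3\setminus\Gamma)$. So the loop disappears before the order parameter has changed, and it leaves a large energy behind. This agrees with the picture of a thin wall given in the Introduction.
\end{remark}

\subsection{Breakdown of dynamic scaling}

Let $U$ be a solution of \eqref{flow} with $\eps=1$ on a flat torus $\Om$, extended periodically to $\R^3$. Given $M\ge1$, we say that $U$ is {\em in the scaling regime at time $t$, with length $\ell$}, if
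\begin{itemize}
\item[(S1)] $E_1(U(t))\le M|\Om|\,\ell^{-2}\log\ell$;
\item[(S2)] the pairs $(x,t')\in\Om\times(t,2t)$ for which $B_{2\ell}(x)$ is $M$-bent for $U(t')$ form a set of measure at least $t|\Om|/M$.
\end{itemize}
Condition (S1) is the upper bound in the formula for the energy density in \cite[(15)]{RB}. Condition (S2) is our formulation of the assumption, made in \cite{RB}, that the same length characterizes the curvature of the vortex lines. It is only required in a fixed fraction of space and time, however small. All constants in our second main result are independent of $\Om$, so it applies in the thermodynamic limit.

\begin{theorem}\label{noscaling}
\begin{itemize}
\item[(i)] There are $C$ and $\ell_0$, depending only on $M$, with the following property. If $U$ is in the scaling regime at time $t$ with length $\ell\ge\ell_0$, then
\begin{equation}\label{fast}
t\le C\ell^4\,\frac{(\log\log\ell)^{16}}{(\log\ell)^3}.
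\end{equation}
In particular, for large $t$ the length cannot obey the law \eqref{BRlaw}.
\item[(ii)] Assume that $U(0)$ has zero mean and that
$$E_1(U(0))+\|U(0)\|^2_{\dot H^{-1}}\le M|\Om|.$$
For every $t_0\ge1$ there is $t_*$, depending only on $M$ and $t_0$, such that $U$ cannot be in the scaling regime, with a length $\ell(t)\ge t^{1/M}$, at all times $t\in[t_0,t_*]$.
\end{itemize}
\end{theorem}

The bound on the $\dot H^{-1}$ norm in (ii) is the natural one for a disordered state with short-range correlations, because $|k|^{-2}$ is locally integrable in three dimensions.

\begin{proof}
(i) Let $\eps=1/\ell$ and $u(x,t')=U(\ell x,t+\ell^4t')$. Then $u$ solves \eqref{flow} on the torus $\Om'=\Om/\ell$, and $E_\eps(u(0))\le M\La|\Om'|$ by (S1). Set $T=t/\ell^4$ and $M'=2|B_8|M^2$. By \eqref{ed} and Chebyshev's inequality, the pairs $(x,t')\in\Om'\times(0,T)$ with $E(u(t');B_8(x))>M'\La$ form a set of measure at most $T|\Om'|/(2M)$.

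By (S2), there remains a set of measure at least $T|\Om'|/(2M)$ on which Proposition~\ref{slope} applies, with constant $M'$. We integrate its conclusion over this set and use \eqref{ed} again, obtaining
$$\frac{T|\Om'|}{2M}\,\La^4\La_1^{-16}\le|B_8|\int_0^T\!\!\int_{\Om'}|\nabla\mu|^2\le|B_8|\,M\La|\Om'| .$$
This is \eqref{fast}.

(ii) Assume that $U$ is in the scaling regime throughout $[t_0,t_*]$, and set
$$\mathcal E(t)=|\Om|^{-1}E_1(U(t)),\qquad D(t)=|\Om|^{-1/2}\|U(t)\|_{\dot H^{-1}} .$$
By (S1) and \eqref{fast}, as soon as $\ell(t)\ge\ell_0$ we have
$$t\,\mathcal E(t)^2\le C\frac{(\log\log\ell(t))^{16}}{\log\ell(t)}.$$
Hence there is $t_1\ge t_0$, depending only on $M$ and $t_0$, such that $\mathcal E(t)\le\frac1{20}t^{-1/2}$ for $t_1\le t\le t_*$.

By \eqref{dist}, $D(t_1)\le C(M,t_0)$ and $D(2t)\le D(t)+(t\mathcal E(t))^{1/2}$. Summing a geometric series, for $t=2^kt_1\le t_*$ we find
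$$D(t)\le D(t_1)+\frac{6}{\sqrt{20}}\,t^{1/4}.$$
Since $U(t)$ has zero mean, interpolation between $\dot H^{-1}$ and $\dot H^1$ gives
$$1-2\mathcal E(t)^{1/2}\le\fint_\Om|U(t)|^2\le D(t)\big(2\mathcal E(t)\big)^{1/2}\le D(t_1)\,t^{-1/4}+\frac12 .$$
This is false when $k$ exceeds a number depending only on $M$ and $t_0$. We obtain a contradiction if $t_*$ is large enough.
\end{proof}

\end{document}
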